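\documentclass[12pt,leqno,a4paper]{amsart}
\usepackage{amssymb,amsmath,enumerate}
\usepackage{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Alp}{\operatorname{Alp}}
\newcommand{\IBr}{\operatorname{IBr}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\HH}{\operatorname{HH}}
\newcommand{\HC}{\operatorname{HC}}
\newcommand{\C}{\operatorname{C}}
\newcommand{\N}{\operatorname{N}}
\newcommand{\Z}{\operatorname{Z}}
\newcommand{\Op}{\operatorname{O}_p}
\newcommand{\grp}[1]{\langle#1\rangle}
\let\veps=\varepsilon
\let\la=\lambda
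\let\Ga=\Gamma

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Local structure and additive invariants of blocks]{Blocks with the same local structure\\ are $p$-adically equivalent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two $p$-blocks of finite groups with the same fusion system and the same K\"ulshammer--Puig classes are related by a virtual $p$-permutation bimodule that is invertible over $\ZZ_{(p)}$. Hence the two block algebras have isomorphic Hochschild (co)homology groups, cyclic homology groups and $p$-local algebraic $K$-groups. For abelian defect groups this gives, at every prime, the isomorphisms of these groups predicted by Brou\'e's conjecture. We also show that the Kn\"orr--Robinson form of Alperin's weight conjecture holds for each of these invariants. The proof uses the recently announced numerical form of the weight conjecture. It does not use the classification of finite simple groups.
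\end{abstract}

\maketitle

\section{Introduction}

Alperin's weight conjecture \cite{Al87} asserts that the number of simple modules of a block can be read off from $p$-local subgroups. Let $p$ be a prime and $G$ a finite group. A weight consists of a $p$-subgroup $R$ of $G$ and a defect zero character of $\N_G(R)/R$, and Brauer induction attaches to it a $p$-block of $G$. If $\Alp(B)$ is the set of conjugacy classes of weights attached to the block $B$, the conjecture says that
\[ |\IBr(B)|=|\Alp(B)|. \]

Navarro--Tiep \cite{NT11} and Sp\"ath \cite{Sp13} reduced the problem to conditions on simple groups. These were then studied family by family; for type $\mathsf B$ see Feng--Li--Zhang \cite{FLZ20} and B.~Zhang \cite{Zh26}. A preprint of OpenAI \cite{OAI26} has now given a proof of the equality for all blocks, by counting covers of curves.

One would like this equality of numbers to come from a relation between algebras (see \cite{Ro26} for a recent discussion of structural approaches). For abelian defect groups, Brou\'e \cite{Br90} predicts such a relation, namely a derived equivalence between a block and its Brauer correspondent. For other defect groups, two blocks with the same local structure need not even have isomorphic centres \cite{Cl00}. In this paper we prove that a weaker relation holds for all defect groups.

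Let $k=\overline{\F}_p$ and let $\cO$ be its ring of Witt vectors. Blocks are taken over $\cO$, and $\bar B=k\otimes_\cO B$. The \emph{local structure} of a block is its fusion system together with its K\"ulshammer--Puig classes (\S\ref{subsec:local}). We write $T(B',B)$ for the split Grothendieck group of those $p$-permutation $(B',B)$-bimodules that are projective on both sides. Products of such classes are tensor products over the middle algebra.

\begin{mainthm}\label{thm:main}
Let $B$ and $B'$ be $p$-blocks of finite groups with the same local structure. Then there are $\gamma\in T(B',B)$, $\delta\in T(B,B')$ and an integer $n$ prime to $p$ such that
\[ \delta\gamma=n[B]\quad\text{and}\quad\gamma\delta=n[B']. \]
If $p$ is odd, then $\cO\otimes T(B',B)$ contains an invertible element whose inverse is its dual.
\end{mainthm}

Thus $B$ and $B'$ cannot be distinguished by any $p$-local invariant on which bimodules act additively. We call these \emph{additive invariants}; see \S\ref{subsec:additive}.

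\begin{maincor}\label{cor:main}
Let $B$ and $B'$ have the same local structure. Then $E(B)\cong E(B')$ for every additive invariant $E$. In particular, the following hold for all $i\ge0$.
\begin{enumerate}[\rm(1)]
\item $\HH_i(B)\cong\HH_i(B')$, $\HH^i(B)\cong\HH^i(B')$ and $\HC_i(B)\cong\HC_i(B')$ as $\cO$-modules, and likewise for $\bar B$ and $\bar B'$ over $k$.
\item $K_i(\bar B)\cong K_i(\bar B')$ and $K_i(B)_{(p)}\cong K_i(B')_{(p)}$.
\item The Cartan matrices of $B$ and $B'$ have the same elementary divisors.
\end{enumerate}
The hypothesis holds if $B$ has abelian defect groups and $B'$ is its Brauer correspondent. It also holds if $B$ and $B'$ are the principal blocks of two groups with isomorphic $p$-fusion systems.
\end{maincor}

For abelian defect groups this gives a closed formula for $\HH^i(\bar B)$ in every degree (Remark \ref{rmk:abelian}). For comparison, the non-vanishing of $\HH^1$ for such blocks of positive defect was obtained only recently, by Antrobus \cite{An26}.

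The second theorem lifts the alternating sum of Kn\"orr and Robinson \cite{KR89} from numbers to algebras. For a chain $\sigma=(1=P_0<\dots<P_n)$ of $p$-subgroups of $G$, let $|\sigma|=n$. Let $B_\sigma$ be the sum of the blocks of the stabilizer $G_\sigma$ that induce to $B$.

\begin{mainthm}\label{thm:chains}
Let $B$ be a block of $G$ of positive defect. For every additive invariant $E$,
\[ \bigoplus_{|\sigma|\ \mathrm{even}}E(B_\sigma)\;\cong\;\bigoplus_{|\sigma|\ \mathrm{odd}}E(B_\sigma), \]
where $\sigma$ runs over the chains up to $G$-conjugacy. All these isomorphisms are induced by one matrix of virtual $p$-permutation bimodules that is invertible over $\ZZ_{(p)}$.
\end{mainthm}

For $E=K_0(-)_{(p)}$ this is the Kn\"orr--Robinson form of the weight conjecture.

The closest earlier work is that of Bouc and Y\i lmaz \cite{BY22}. They introduced the category $\cT_R$ of \S\ref{subsec:category} and called isomorphism in it \emph{functorial equivalence over $R$}. This notion weakens the $p$-permutation equivalences of \cite{BP20}. Over an algebraically closed field of characteristic $0$ they proved semisimplicity, and Boltje, Bouc and Y\i lmaz \cite{BBY25} reformulated the weight conjecture as the analogue of Theorem \ref{thm:chains} for such coefficients. See also the functorial identity in \cite{OAI26}. However, an equivalence in characteristic $0$ gives no maps between $p$-torsion groups such as $\HH^i(\bar B)$. We remove this obstacle with the following theorem, which does not depend on the weight conjecture. Here $\KK$ is an algebraic closure of the fraction field of $\cO$, and $r(X,Y)$ is the rank of the group of morphisms from $X$ to $Y$ in $\cT_\ZZ$.

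\begin{mainthm}\label{thm:criterion}
Let $X$ and $Y$ be finite direct sums of blocks of finite groups. The following are equivalent.
\begin{enumerate}[\rm(1)]
\item $X\cong Y$ in $\cT_{\ZZ_{(p)}}$.
\item $X\cong Y$ in $\cT_k$.
\item $X\cong Y$ in $\cT_\KK$.
\item $r(X,X)+r(Y,Y)=r(X,Y)+r(Y,X)$.
\end{enumerate}
\end{mainthm}

To prove it we filter $\cT_\cO$ by the order of vertices. The layers are governed by group algebras, whose projective modules are determined by their characters. The groups $\Out(Q,u)$ that occur are those by which Bouc and Y\i lmaz label simple functors \cite{BY22,BY24}, and Section \ref{sec:standard} is a short integral form of their reduction. Similar filtrations of the Burnside category were used by Martino--Priddy \cite{MP95} and Webb \cite{We10}. Each number in (4) is a sum of numbers of simple modules of local subgroups of a direct product. So Theorem \ref{thm:main} can be deduced by applying the weight conjecture to these subgroups, and no equivariant form of the conjecture is required.

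Theorems \ref{thm:main} and \ref{thm:chains} and Corollary \ref{cor:main} rely on the preprint \cite{OAI26}, through Theorem \ref{thm:BAW} only. They prove neither Brou\'e's conjecture nor Dade's conjecture. Our isomorphisms need not respect products (Remark \ref{rmk:sharp}), and we obtain no statement on heights of characters.

Section \ref{sec:prelim} fixes notation and states the results that we quote. In Section \ref{sec:standard} we find generators of $\cT_\cO$, and in Section \ref{sec:criterion} we use them to prove Theorem \ref{thm:criterion}. Section \ref{sec:count} computes the ranks $r(X,Y)$. The remaining statements are deduced in Section \ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

\subsection{General notation}
Groups are finite and modules are finitely generated. We identify $k^\times$ with the group of $p'$-roots of unity of $\cO$. Thus Brauer characters, and homomorphisms $\la\colon G\to k^\times$, take values in $\cO$. We also write $\la$ for the corresponding one-dimensional $kG$-module.

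For a $p$-subgroup $P$ of $G$, the Brauer homomorphism $\Br_P$ is truncation to $k\C_G(P)$. If $e$ is a central idempotent of $kG$, then $l(G,e)$ is the number of simple $kGe$-modules. For a finite-dimensional $k$-algebra $A$, the number of simple projective $A$-modules is $z(A)$.

\subsection{The local structure of a block}\label{subsec:local}
We refer to \cite[Part IV]{AKO11} and \cite[Chap.~8]{Li18}. Let $B$ be a block of $G$ with $\bar B=kGe$, and fix a maximal $e$-Brauer pair $(D,e_D)$. For $Q\le D$, let $(Q,e_Q)$ be the unique Brauer pair contained in $(D,e_D)$. Conjugation of these pairs in $G$ defines the fusion system $\cF$ of $B$ on $D$.

A subgroup $Q\le D$ is $\cF$-centric if and only if $(Q,e_Q)$ is self-centralizing, that is, $e_Q$ has defect group $\Z(Q)$. In that case $kQ\C_G(Q)e_Q$ has a unique simple module $V_Q$, and $V_Q$ is projective for $Q\C_G(Q)/Q$. Extend $V_Q$ to a projective representation of $\N_G(Q,e_Q)$ whose factor set is inflated from
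\[ \Out_\cF(Q)=\N_G(Q,e_Q)/Q\C_G(Q). \]
The class $\alpha_Q\in H^2(\Out_\cF(Q),k^\times)$ of this factor set is the \emph{K\"ulshammer--Puig class} at $Q$.

Two blocks have \emph{the same local structure} if some isomorphism between their defect groups identifies their fusion systems, and identifies their classes $\alpha_Q$ for all centric $Q$.

\subsection{The weight conjecture}
We use the main theorem of \cite{OAI26} in the following standard form.

\begin{thm}[{\cite{OAI26}}]\label{thm:BAW}
For every finite group $G$ and every central idempotent $e$ of $kG$,
\[ l(G,e)=\sum_R z\bigl(k[\N_G(R)/R]\,\overline{\Br_R(e)}\bigr), \]
where $R$ runs over the $p$-subgroups of $G$ up to conjugacy, and the bar denotes the image modulo $R$.
\end{thm}

Only subgroups $R$ containing $\Op(G)$ contribute to this sum.

Let $\bar B=kGe$. For a chain $\sigma=(1=P_0<\dots<P_n)$ put $e_\sigma=\Br_{P_n}(e)$. This is a central idempotent of $kG_\sigma$, and $\bar B_\sigma=kG_\sigma e_\sigma$. By \cite[Thm.~3.8]{KR89}, Theorem \ref{thm:BAW} implies that
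\begin{equation}\label{equ:KR}
\sum_{\sigma/G}(-1)^{|\sigma|}\,l(G_\sigma,e_\sigma)=0\qquad\text{if $B$ has positive defect.}
\end{equation}

\subsection{$p$-permutation modules}\label{subsec:pperm}
A $p$-permutation module is a direct summand of a permutation module. Such modules lift uniquely from $k$ to $\cO$, so we may calculate over $k$. Let $M(P)$ denote the Brauer quotient of a $k\Ga$-module $M$ at a $p$-subgroup $P$. We need the following facts from \cite{Br85}.
\begin{enumerate}[(P1)]
\item If $M$ is an indecomposable $p$-permutation module, then $M(P)\ne0$ if and only if $P$ lies in a vertex of $M$.
\item The map $M\mapsto M(P)$ is a bijection from the indecomposable $p$-permutation modules with vertex $P$ to the indecomposable projective $k[\N_\Ga(P)/P]$-modules. For a central idempotent $e$ of $k\Ga$ we have $(eM)(P)=\Br_P(e)M(P)$.
\item The module $\Ind_L^\Ga\la$ is a sum of lines indexed by $\Ga/L$. Its Brauer quotient at $P$ is the sum of the lines indexed by the $P$-fixed cosets.
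\end{enumerate}

\subsection{The category $\cT_R$}\label{subsec:category}
A $(kH,kG)$-bimodule is a $k[H\times G]$-module via $(h,g)m=hmg^{-1}$. A subgroup of $H\times G$ is \emph{twisted diagonal} if both projections are injective on it. An indecomposable $p$-permutation bimodule is projective on both sides if and only if its vertices are twisted diagonal. Let $T(H,G)$ be the free abelian group on the isomorphism classes of these bimodules. It has finite rank.

Let $R$ be a commutative ring. Consider the category whose objects are the finite groups, with $\Hom(G,H)=R\otimes T(H,G)$ and with composition given by tensor product. We obtain $\cT_R$ from it by adjoining finite direct sums and images of idempotents. A block, or sum of blocks, $B$ of $G$ is viewed as the image of the idempotent $[B]\in T(G,G)$. Then $\Hom(B,B')=R\otimes T(B',B)$. Taking duals of bimodules gives a contravariant $R$-linear involution $x\mapsto x^\vee$ with $[B]^\vee=[B]$.

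\begin{thm}[Bouc--Y\i lmaz \cite{BY22}]\label{thm:semisimple}
The category of $\KK$-linear functors from $\cT_\KK$ to $\KK$-vector spaces is semisimple.
\end{thm}

By Yoneda's lemma, the endomorphism algebra of each object of $\cT_\KK$ is therefore a finite-dimensional semisimple algebra.

\subsection{Additive invariants}\label{subsec:additive}
An \emph{additive invariant} $E$ takes values in a $\ZZ_{(p)}$-linear additive category. It assigns an object $E(B)$ to each sum of blocks $B$ of a finite group. It assigns a morphism $E(M)\colon E(B)\to E(B')$ to each isomorphism class of $(B',B)$-bimodules $M$ that are projective on both sides. We require
\[ E({}_BB_B)=\mathrm{id},\qquad E(N\otimes_{B'}M)=E(N)E(M),\qquad E(M\oplus M')=E(M)+E(M'). \]
By linearity, an isomorphism $\bigoplus_i B_i\cong\bigoplus_j B'_j$ in $\cT_{\ZZ_{(p)}}$ induces an isomorphism $\bigoplus_iE(B_i)\cong\bigoplus_jE(B'_j)$.

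\section{Standard objects}\label{sec:standard}

Throughout this section we work in $\cT_\cO$.

\subsection{Elementary morphisms}
Let $\pi\colon L\to H$ be a homomorphism whose kernel is a $p'$-group. Viewing $kH$ as a bimodule through $\pi$ gives classes $\pi_*\in T(H,L)$ and $\pi^*\in T(L,H)$. For $\la\in\Hom(L,k^\times)$, let $t_\la\in T(L,L)$ be the class of the module induced from the character $\la$ of the diagonal of $L\times L$.

On left modules, these three bimodules act as induction along $\pi$, restriction along $\pi$, and tensoring with $\la$. Hence, for characters of the appropriate groups,
\begin{equation}\label{equ:rel}
t_\la t_\mu=t_{\la\mu},\qquad t_\la\pi_*=\pi_*t_{\la\circ\pi},\qquad \pi^*t_\la=t_{\la\circ\pi}\pi^*.
\end{equation}
If $\pi_1\colon L\to H$ and $\pi_2\colon L\to G$ have $p'$-kernels, then transitivity of induction gives
\begin{equation}\label{equ:ind}
\pi_{1*}\,t_\la\,\pi_2^*=\bigl[k[H\times G]\otimes_{kL}\la\bigr].
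\end{equation}

A \emph{marked group} is a pair $(L,w)$ with $L=P\rtimes\grp w$, where $P$ is a $p$-group and $w$ is a $p'$-element. Put
\[ \veps_w=\frac1{|\grp w|}\sum_{\la\in\Hom(L,k^\times)}\la(w)^{-1}t_\la\;\in\;\cO\otimes T(L,L). \]
This is an idempotent, and $t_\la\veps_w=\veps_wt_\la=\la(w)\veps_w$. We denote its image by $(L,\veps_w)$.

Let $(L',w')$ be another marked group, and let $\pi\colon L\to L'$ have $p'$-kernel. By (\ref{equ:rel}) and the orthogonality relations,
\begin{equation}\label{equ:orth}
\veps_{w'}\pi_*\veps_w=c\,\pi_*\veps_w,\qquad \veps_w\pi^*\veps_{w'}=c\,\veps_w\pi^*,
\end{equation}
where $c=1$ if $\pi(w)\in w'\Op(L')$ and $c=0$ otherwise.

Let $Q$ be a $p$-group and let $u\in\Aut(Q)$ have $p'$-order. We call
\[ S(Q,u)=(Q\rtimes\grp u,\veps_u) \]
a \emph{standard object of level} $|Q|$.

\begin{lem}\label{lem:faithful}
For each marked group $(L,w)$, the object $(L,\veps_w)$ is isomorphic to a standard object of level $|\Op(L)|$.
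\end{lem}

\begin{proof}
Let $P=\Op(L)$ and $Z=\C_{\grp w}(P)$. Then $Z$ is a central $p'$-subgroup of $L$. Let $q\colon L\to L/Z$ be the quotient map and put $u=q(w)$. Then $(L/Z,\veps_u)=S(P,u)$.

By (\ref{equ:ind}), $q_*t_\la q^*$ equals $t_\la$ if $\la$ is trivial on $Z$, and is $0$ otherwise. So
\[ q_*\veps_wq^*=|Z|^{-1}\veps_u. \]
For $\mu\in\Hom(Z,k^\times)$, let $x_\mu$ be the class of the summand of the bimodule $kL$ on which $Z$ acts from the left by $\mu$. Then $q^*q_*=x_1$, $\sum_\mu x_\mu=1$ and $t_\la x_1t_\la^{-1}=x_{\la|_Z}$. Each $\mu$ extends to $L$, because $Z$ embeds in the cyclic group $L/P$. Hence $\veps_wx_\mu\veps_w$ does not depend on $\mu$, and
\[ \veps_wq^*q_*\veps_w=|Z|^{-1}\veps_w. \]
Together with (\ref{equ:orth}), these formulas show that $q_*\veps_w$ and $|Z|\veps_wq^*$ are inverse isomorphisms.
\end{proof}

\subsection{The vertex filtration}

\begin{lem}\label{lem:span}
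Let $M$ be an indecomposable $p$-permutation $(kH,kG)$-bimodule with twisted diagonal vertex $V$. Then $[M]$ is an $\cO$-linear combination of elements
\[ \eta_{L,w}=\pi_{1*}\veps_w\pi_2^*=\frac1{|\grp w|}\sum_\la\la(w)^{-1}\bigl[\Ind_L^{H\times G}\la\bigr]. \]
Here $(L,w)$ is a marked subgroup of $H\times G$ such that $\Op(L)$ is conjugate to a subgroup of $V$, and $\pi_1,\pi_2$ are the projections of $L$.
\end{lem}

\begin{proof}
The projections have $p'$-kernels since $\Op(L)$ is twisted diagonal. The two expressions for $\eta_{L,w}$ agree by (\ref{equ:ind}).

Put $N=\N_{H\times G}(V)$ and $\bar N=N/V$. For a $p'$-element $w\in N$ with image $\bar w\in\bar N$, (P3) shows that the Brauer quotient of $\eta_{V\grp w,w}$ at $V$ is
\[ y_w=\frac1{|\grp w|}\sum_\la\la(w)^{-1}\bigl[\Ind_{\grp{\bar w}}^{\bar N}\la\bigr]\;\in\;\cO\otimes K_0(k\bar N). \]
The $\cO$-module $\cO\otimes K_0(k\bar N)$ is dual to the $\cO$-span of $\IBr(\bar N)$. This span consists of all $\cO$-valued functions on the $p$-regular classes, because the irreducible Brauer characters are linearly independent modulo $p$. The element $y_w$ is the functional $\varphi\mapsto\varphi(\bar w^{-1})/|\grp w|$. Every $p'$-element of $\bar N$ lifts to a $p'$-element of $N$, so the elements $y_w$ span $\cO\otimes K_0(k\bar N)$.

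Write $[M(V)]=\sum a_wy_w$ with $a_w\in\cO$. Then $[M]-\sum a_w\eta_{V\grp w,w}$ is a combination of relatively $V$-projective modules, and its Brauer quotient at $V$ is zero. By (P1) and (P2), it involves only modules whose vertices are conjugate to proper subgroups of $V$. The result follows by induction on $|V|$.
\end{proof}

For a power $m$ of $p$, let $\cJ_m$ be spanned by the indecomposable bimodules whose vertices have order less than $m$. If $V\le H\times G$ and $V'\le H'\times H$ are twisted diagonal, then
\[ k[(H'\times H)/V']\otimes_{kH}k[(H\times G)/V] \]
is a permutation module whose point stabilizers embed in both $V$ and $V'$. Thus $\cJ_m$ is an ideal, and it extends to an ideal of $\cT_\cO$.

\begin{lem}\label{lem:ideal}
Every morphism of $\cT_\cO$ is a sum of morphisms that factor through standard objects. It lies in $\cJ_m$ if and only if these objects can be chosen of level less than $m$.
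\end{lem}

\begin{proof}
The element $\eta_{L,w}$ factors through $(L,\veps_w)$. So Lemmas \ref{lem:faithful} and \ref{lem:span} give the first assertion and the ``only if'' part. Conversely, all bimodules in $T(Q\rtimes\grp u,Q\rtimes\grp u)$ have vertices of order at most $|Q|$. So the identity of $S(Q,u)$ lies in $\cJ_m$ when $|Q|<m$.
\end{proof}

\subsection{Morphisms between standard objects}
An \emph{isomorphism} $(Q,u)\to(Q',u')$ is an isomorphism of groups $f\colon Q\rtimes\grp u\to Q'\rtimes\grp{u'}$ with $f(u)=u'$. It gives an isomorphism $f_*\veps_u\colon S(Q,u)\to S(Q',u')$. Call two such maps $f$ \emph{equivalent} if they differ by an inner automorphism of $Q'\rtimes\grp{u'}$. Equivalent maps give the same $f_*$. Let $\Out(Q,u)$ be the group of equivalence classes of automorphisms of $(Q,u)$.

\begin{prop}\label{prop:layer}
Let $|Q|=|Q'|=m$. Then $\Hom(S(Q,u),S(Q',u'))/\cJ_m$ is free over $\cO$. It has as a basis the elements $f_*\veps_u$, where $f$ runs over the isomorphisms $(Q,u)\to(Q',u')$ up to equivalence. In particular,
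\[ \End(S(Q,u))/\cJ_m\cong\cO\Out(Q,u). \]
\end{prop}

\begin{proof}
Put $G=Q\rtimes\grp u$ and $H=Q'\rtimes\grp{u'}$. For an isomorphism $f$, let
\[ \Ga_f=\{(f(x),x)\mid x\in G\} \]
be its graph.

By Lemmas \ref{lem:span} and \ref{lem:ideal}, the quotient is spanned by the elements $\veps_{u'}\eta_{L,w}\veps_u$ with $|\Op(L)|=m$. Suppose that such an element is non-zero. By (\ref{equ:orth}), it equals $\eta_{L,w}$, and $w\in u'Q'\times uQ$. By the Schur--Zassenhaus theorem, $w$ is conjugate to $(u',u)$ in $H\times G$. Conjugating $(L,w)$ does not change $\eta_{L,w}$, so we may assume that $w=(u',u)$.

The group $\Op(L)$ is twisted diagonal of order $m$, so it is the graph of an isomorphism $f\colon Q\to Q'$. Since $w$ normalizes this graph, $fuf^{-1}=u'$ in $\Aut(Q')$. Thus $f$ extends to an isomorphism $(Q,u)\to(Q',u')$. Then $L=\Ga_f$ and $\eta_{L,w}=f_*\veps_u$. So the given elements span the quotient.

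To prove independence, fix $f$. For a bimodule $M$, let $s_f(M)$ be the value at $(u',u)$ of the Brauer character of $M(\Op(\Ga_f))$. This defines a linear form $s_f$ on $\cO\otimes T(H,G)$, which vanishes on $\cJ_m$ by (P1).

Let $g$ be another isomorphism, and let $n_{f,g}$ be the number of cosets in $(H\times G)/\Ga_g$ fixed by $\Ga_f$. The class $g_*t_\la$ is that of $\Ind_{\Ga_g}^{H\times G}(\la\circ\pi_2)$. The group $\Ga_f$ is generated by $\Op(\Ga_f)$ and $(u',u)$. So (P3) gives $s_f(g_*t_\la)=\la(u)\,n_{f,g}$, and therefore
\[ s_f(g_*\veps_u)=n_{f,g}. \]
This integer is non-zero exactly when $\Ga_f$ and $\Ga_g$ are conjugate, that is, when $f$ and $g$ are equivalent. As $\cO$ is a domain of characteristic $0$, independence follows.
\end{proof}

\section{A criterion for $p$-adic equivalence}\label{sec:criterion}

In $\cT_\cO$ idempotents split, and the morphism modules are finitely generated over the complete ring $\cO$. So the Krull--Schmidt theorem holds in $\cT_\cO$. It also holds in $\cT_\KK$.

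\begin{prop}\label{prop:rigid}
If two objects $X$ and $Y$ of $\cT_\cO$ become isomorphic in $\cT_\KK$, then they are isomorphic in $\cT_\cO$.
\end{prop}

\begin{proof}
Let $U$ be an indecomposable object. Its endomorphism ring is local. If we write $1_U$ as a sum as in Lemma \ref{lem:ideal}, then one of the terms is invertible. Hence $U$ is a summand of a standard object. Define the \emph{level} of $U$ as the least level of such a standard object. The same argument shows that $1_U\in\cJ_m$ if and only if $U$ has level less than $m$.

After cancelling, we may assume that $X$ and $Y$ have no common indecomposable summand. Suppose that $X\oplus Y\ne0$, and let $m$ be the largest level of one of its indecomposable summands. We may assume that such a summand $U_0$ occurs in $X$. Choose a standard object $S=S(Q,u)$ of level $m$ that has $U_0$ as a summand, and put $A=\Out(Q,u)$. By Proposition \ref{prop:layer},
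\[ \Phi(U)=\Hom(S,U)/\cJ_m \]
defines an $\cO$-linear functor $\Phi$ from $\cT_\cO$ to right $\cO A$-modules.

Let $U$ be indecomposable of level at most $m$, and suppose that $\Phi(U)\ne0$. Then $1_U\notin\cJ_m$, so $U$ has level $m$. Thus $U$ is a summand of some $S(Q',u')$ with $|Q'|=m$. Since $\Phi(S(Q',u'))\neq0$, Proposition \ref{prop:layer} shows that $(Q',u')\cong(Q,u)$. So $U$ is the image of a primitive idempotent $i\in\End(S)$ that does not lie in $\cJ_m$.

Conversely, for the image $U$ of any such idempotent $i$ we have $\Phi(U)=\bar\imath\,\cO A$, where $\bar\imath$ is the image of $i$ in $\cO A$. By the lifting theorem for idempotents \cite[Thm.~3.2]{Th95}, $\bar\imath$ is primitive. Moreover, two such idempotents are conjugate in $\End(S)$ if their images are conjugate in $\cO A$.

It follows that $\Phi(X)$ and $\Phi(Y)$ are projective $\cO A$-modules with no common indecomposable summand. Also $\Phi(X)\ne0$, since $\Phi(U_0)\ne0$. On the other hand, an isomorphism $X\cong Y$ in $\cT_\KK$ gives $\KK\otimes\Phi(X)\cong\KK\otimes\Phi(Y)$. Projective $\cO A$-modules with the same character are isomorphic \cite[\S16.1]{Se77}. This is a contradiction.
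\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Let $\Lambda$ be the endomorphism ring of $X\oplus Y$ in $\cT_\ZZ$. It is free of finite rank over $\ZZ$. Put $P_X=1_X\Lambda$ and $P_Y=1_Y\Lambda$. Then $X\cong Y$ in $\cT_R$ if and only if the projective $R\otimes\Lambda$-modules $R\otimes P_X$ and $R\otimes P_Y$ are isomorphic.

It is clear that (1) implies (4).

Assume (4). By Theorem \ref{thm:semisimple}, $\KK\otimes\Lambda$ is semisimple. Let $a_j$ and $b_j$ be the multiplicities of its simple modules in $\KK\otimes P_X$ and $\KK\otimes P_Y$. Then
\[ \sum_j(a_j-b_j)^2=r(X,X)-r(X,Y)-r(Y,X)+r(Y,Y)=0. \]
So $a_j=b_j$ for all $j$, and (3) holds.

If (3) holds, then $X\cong Y$ in $\cT_\cO$ by Proposition \ref{prop:rigid}. Reducing modulo $p$ gives (2).

Assume (2). By the Noether--Deuring theorem, $P_X/pP_X\cong P_Y/pP_Y$ as $\Lambda/p\Lambda$-modules. By projectivity, this isomorphism lifts to a homomorphism $\ZZ_{(p)}\otimes P_X\to\ZZ_{(p)}\otimes P_Y$. Its determinant over $\ZZ_{(p)}$ is a unit, so (1) holds.
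\end{proof}

\section{Counting bimodules}\label{sec:count}

Let $B$ be a sum of blocks of $G$ with $\bar B=kGe$, and let $C$ be a block of a group $H$. Let $f$ be the image of the identity of $\bar C$ under the anti-automorphism $h\mapsto h^{-1}$ of $kH$. Then $(\bar B,\bar C)$-bimodules are the modules for $k[G\times H](e\otimes f)$. By (P2),
\begin{equation}\label{equ:rank}
r(C,B)=\sum_\Delta l\bigl(\N_{G\times H}(\Delta),\Br_\Delta(e\otimes f)\bigr),
\end{equation}
where $\Delta$ runs over the twisted diagonal $p$-subgroups of $G\times H$ up to conjugacy. We keep $C$, $H$ and $f$ fixed in this section.

\subsection{Blocks with the same local structure}

\begin{prop}\label{prop:local}
If the blocks $B$ and $B'$ have the same local structure, then $r(C,B)=r(C,B')$.
\end{prop}

\begin{proof}
Keep the notation of \S\ref{subsec:local} for $B$. Let $D^H$, $f_Q$, $\cF^H$, $V^H_Q$ and $\alpha^H_Q$ be the corresponding data for the block $f$ of $H$. We express $r(C,B)$ in terms of $\cF$, $\cF^H$ and the classes $\alpha_Q$, $\alpha_Q^H$.

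Put $\Ga=G\times H$ and $\beta=e\otimes f$. Apply Theorem \ref{thm:BAW} to each term of (\ref{equ:rank}). The subgroups $R\le\N_\Ga(\Delta)$ that contribute contain $\Delta$. For these, $\C_\Ga(R)\le\N_\Ga(\Delta)$ and $\Br_R(\Br_\Delta(\beta))=\Br_R(\beta)$.

A simple projective module of $\N_\Ga(\Delta,R)/R$ lies over a simple projective module of the normal subgroup $R\C_\Ga(R)/R$. If it is counted in our sum, the latter module is the unique simple module $V$ of a self-centralizing $\beta$-Brauer pair $(R,g)$. Clifford theory now gives
\begin{equation}\label{equ:triples}
r(C,B)=\sum_{(\Delta,R,g)}z(k_\alpha A),\qquad A=\N_\Ga(\Delta,R,g)/R\C_\Ga(R).
\end{equation}
The sum is over the $\Ga$-classes of triples in which $(R,g)$ is a self-centralizing $\beta$-Brauer pair and $\Delta$ is a twisted diagonal normal subgroup of $R$. The class $\alpha\in H^2(A,k^\times)$ is the obstruction to extending $V$. (Replacing $\alpha$ by its inverse gives the opposite algebra, and so does not change $z$.)

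We next describe these triples. Let $R_1\le G$ and $R_2\le H$ be the projections of a $p$-subgroup $R\le\Ga$. Then
\[ \C_\Ga(R)=\C_G(R_1)\times\C_H(R_2),\qquad \Br_R(\beta)=\Br_{R_1}(e)\otimes\Br_{R_2}(f). \]
So the $\beta$-Brauer pairs at $R$ are the pairs $(R,g_1\otimes g_2)$, where $(R_1,g_1)$ is an $e$-Brauer pair and $(R_2,g_2)$ is an $f$-Brauer pair. After conjugation in $\Ga$ we may assume that
\[ R\le D\times D^H,\qquad g_1=e_{R_1},\qquad g_2=f_{R_2}. \]
A defect group of $g_1\otimes g_2$ is a product of defect groups of the factors. It contains $\Z(R_1)\times\Z(R_2)$, which in turn contains $\Z(R)$. Hence $(R,g_1\otimes g_2)$ is self-centralizing if and only if
\begin{equation}\label{equ:centric}
R_1\text{ is $\cF$-centric},\quad R_2\text{ is $\cF^H$-centric},\quad\text{and}\quad \Z(R_1)\times\Z(R_2)\le R.
\end{equation}
Two triples of this form, with subgroups $(\Delta,R)$ and $(\Delta',R')$, are $\Ga$-conjugate if and only if there are isomorphisms $\phi_1\colon R_1\to R_1'$ in $\cF$ and $\phi_2\colon R_2\to R_2'$ in $\cF^H$ such that $\phi_1\times\phi_2$ maps $(\Delta,R)$ to $(\Delta',R')$. Thus the index set of (\ref{equ:triples}) is determined by $\cF$ and $\cF^H$.

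In the same way, $A$ is the stabilizer of $(\Delta,R)$ in $\Aut_\cF(R_1)\times\Aut_{\cF^H}(R_2)$, taken modulo the image of $R$. It comes with a natural homomorphism
\[ \rho\colon A\to\Out_\cF(R_1)\times\Out_{\cF^H}(R_2). \]
By (\ref{equ:centric}), the modules $V_{R_1}$ and $V^H_{R_2}$ are defined, and $V$ is the restriction of $V_{R_1}\otimes V^H_{R_2}$ to $R\C_\Ga(R)$. Choose projective extensions of the two factors as in \S\ref{subsec:local}, and restrict their tensor product to $\N_\Ga(\Delta,R,g)$. This gives a projective extension of $V$, so
\[ \alpha=\rho^*(\alpha_{R_1}\times\alpha^H_{R_2}). \]
Therefore the right-hand side of (\ref{equ:triples}) depends on $B$ only through its local structure.
\end{proof}

\subsection{Chains}
The cancellation in the next proof is that of Kn\"orr and Robinson \cite{KR89}; compare also \cite{BBY25}.

\begin{prop}\label{prop:chains}
If $B$ is a block of $G$ of positive defect, then
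\[ \sum_{\sigma/G}(-1)^{|\sigma|}\,r(C,B_\sigma)=0. \]
\end{prop}

\begin{proof}
By (\ref{equ:rank}), the sum equals
\begin{equation}\label{equ:pairs}
\sum_{(\sigma,\Delta)}(-1)^{|\sigma|}\,l\bigl(\N_{G_\sigma\times H}(\Delta),\Br_\Delta(e_\sigma\otimes f)\bigr).
\end{equation}
Here $(\sigma,\Delta)$ runs over the $(G\times H)$-classes of pairs in which $\Delta$ is a twisted diagonal $p$-subgroup of $G_\sigma\times H$. The terms with $\Delta=1$ add up to $l(H,f)$ times the sum in (\ref{equ:KR}), which is zero.

Suppose that $\Delta\ne1$, and let $Q$ be its projection to $G$. Then $Q\neq1$, and $Q$ normalizes $\sigma=(P_0<\dots<P_n)$. Let $i$ be the largest index with $Q\not\le P_i$. If $i<n$, then $P_iQ\le P_{i+1}$. Define $\sigma'$ by deleting $P_iQ$ from $\sigma$ if it occurs there, and by inserting it after $P_i$ otherwise. The map $(\sigma,\Delta)\mapsto(\sigma',\Delta)$ is a $(G\times H)$-equivariant involution that changes the parity of the chain.

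By equivariance, $\N_{G_\sigma\times H}(\Delta)=\N_{G_{\sigma'}\times H}(\Delta)$. The product of $Q$ with the largest member of the chain is the same for $\sigma$ and $\sigma'$, so
\[ \Br_Q(e_\sigma)=\Br_{P_nQ}(e)=\Br_Q(e_{\sigma'}). \]
Hence the terms of (\ref{equ:pairs}) with $\Delta\ne1$ cancel in pairs.
\end{proof}

\section{The main results}\label{sec:proofs}

\subsection{Equivalences}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Proposition \ref{prop:local} with $C=B$ and with $C=B'$. This gives $r(B,B)=r(B,B')$ and $r(B',B)=r(B',B')$. By Theorem \ref{thm:criterion}, $B\cong B'$ in $\cT_{\ZZ_{(p)}}$. Clearing the denominators of an isomorphism and of its inverse yields $\gamma$, $\delta$ and $n$.

Now let $p$ be odd. The element $h=\gamma^\vee\gamma$ is a unit of the finite $\cO$-algebra $\cO\otimes T(B,B)$, and $h^\vee=h$. Since $h^{-1}$ is integral over $\cO$, the element $h$ is also a unit of $\cO[h]$. This commutative algebra is a product of complete local rings with residue field $k$. By Hensel's lemma, $h=s^2$ for some unit $s\in\cO[h]$, and then $s^\vee=s$. The invertible element $\gamma_0=\gamma s^{-1}$ satisfies $\gamma_0^\vee\gamma_0=s^{-1}hs^{-1}=[B]$.
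\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:chains}]
Let $X$ and $Y$ be the direct sums of the objects $B_\sigma$ over the classes of even and of odd chains respectively. By Proposition \ref{prop:chains}, $r(C,X)=r(C,Y)$ for every block $C$ of every finite group. Summing over the blocks that occur in $X$, and then over those in $Y$, we get $r(X,X)=r(X,Y)$ and $r(Y,X)=r(Y,Y)$. So $X\cong Y$ in $\cT_{\ZZ_{(p)}}$ by Theorem \ref{thm:criterion}. Now apply $E$ as in \S\ref{subsec:additive}.
\end{proof}

\subsection{Homology and $K$-theory}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The first assertion follows from Theorem \ref{thm:main} and \S\ref{subsec:additive}.

(1) Hochschild and cyclic homology, of $B$ over $\cO$ or of $\bar B$ over $k$, are additive invariants \cite{Ke98}. A block is a symmetric algebra, so its Hochschild cochain complex is the linear dual of its Hochschild chain complex. The statement on $\HH^i$ then follows from the universal coefficient theorem.

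(2) A bimodule as in \S\ref{subsec:additive} induces an exact functor between categories of projective modules. A direct sum of such functors induces the sum of the maps on $K$-groups. Hence $K_i(B)_{(p)}$ and $K_i(\bar B)_{(p)}$ are additive invariants. For $i=0$ this shows that $\bar B$ and $\bar B'$ have the same number $l$ of simple modules, so that $K_0(\bar B)\cong K_0(\bar B')$.

Let $i>0$, and let $J$ be the radical of $\bar B$. The map $\bar B\to\bar B/J$ splits, so
\[ K_i(\bar B)\cong K_i(k)^l\oplus K_i(\bar B,J). \]
The first summand is a torsion group without $p$-torsion \cite{Qu72}. The second is a $p$-primary torsion group \cite[Thm.~A]{GH11}. Thus $K_i(\bar B)\cong K_i(k)^l\oplus K_i(\bar B)_{(p)}$, and the same holds for $\bar B'$.

(3) The bimodules of \S\ref{subsec:additive} act compatibly on the source and the target of the Cartan map. Its cokernel is a finite $p$-group, and so it is an additive invariant. The cokernel and the number $l$ determine the elementary divisors.

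It remains to check the two examples. Suppose that $D$ is abelian and that $B'$ is the Brauer correspondent of $B$ in $\N_G(D)$. Then $(D,e_D)$ is a maximal Brauer pair for both blocks. Both fusion systems consist of the restrictions of the automorphisms of $D$ induced by $\N_G(D,e_D)$. The only centric subgroup is $D$, and the class $\alpha_D$ is defined inside $\N_G(D,e_D)$. So the two local structures agree.

For a principal block, Brauer's third main theorem shows that every $e_Q$ is principal. Hence $\cF$ is the fusion system of the group, every $V_Q$ is the trivial module, and every $\alpha_Q$ is trivial.
\end{proof}

\begin{rmk}\label{rmk:abelian}
Let $B$ have an abelian defect group $D$ and inertial quotient $I$. By \cite{Ku85}, the Brauer correspondent of $\bar B$ is Morita equivalent to a twisted group algebra $k_\alpha(D\rtimes I)$, where $\alpha$ is given by the class $\alpha_D$. Corollary \ref{cor:main} and the centralizer decomposition for this algebra give
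\[ \HH^i(\bar B)\cong\bigoplus_{u}\Bigl(k\C_D(u)\otimes H^i(\C_D(u),k)\otimes k\hat u\Bigr)^{\C_I(u)}. \]
Here $u$ runs over the conjugacy classes of $I$, and $k\hat u$ is the line of $k_\alpha I$ indexed by $u$. The group $\C_I(u)$ acts on all three factors by conjugation.
\end{rmk}

\begin{rmk}\label{rmk:sharp}
The Sylow $2$-subgroups of $\mathrm{Sz}(8)$ intersect trivially. So the principal $2$-blocks of $\mathrm{Sz}(8)$ and of a Sylow normalizer have the same local structure, and Theorem \ref{thm:main} applies to them. By Cliff \cite{Cl00}, their centres over a splitting discrete valuation ring of characteristic $0$ are not isomorphic. Thus the isomorphisms of Corollary \ref{cor:main}(1) cannot in general be chosen to be ring isomorphisms. For the same reason, Theorem \ref{thm:main} cannot in general be strengthened to a derived equivalence, or to a $p$-permutation equivalence in the sense of \cite{BP20}.
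\end{rmk}

\end{document}
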